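\documentclass[runningheads]{llncs}
\usepackage{amsmath,amssymb}
\usepackage[ruled,linesnumbered,noend]{algorithm2e}
\newcommand{\En}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\dist}{\mathrm{dist}}

\title{Exactly $k$ Sparse Cuts in Minor-Free Graphs via Uncrossing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
The $k$-way expansion $\rho_k$ of a graph is the smallest value such that the graph has $k$ disjoint vertex sets of expansion at most that value. Higher-order Cheeger inequalities bound it in terms of the eigenvalues $\lambda_1\le\lambda_2\le\cdots$ of the normalized Laplacian. For planar graphs, the known bounds either change the index, as in $\rho_k=O(\sqrt{\lambda_{2k}})$ (Lee, Oveis Gharan and Trevisan), or lose a factor that grows with $k$, as in $\rho_k=O(\sqrt{\lambda_k\log k})$ (Li).

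In this paper we show that neither loss is needed. Every weighted planar graph satisfies $\rho_k=O(\sqrt{\lambda_k})$ for all $k$, and every $K_r$-minor-free graph satisfies $\rho_k=O(\log r)\sqrt{\lambda_k}$. The proof is a reduction, valid in all graphs, from finding all $k$ sets to finding three quarters of them, at the price of an absolute constant. For $K_r$-minor-free graphs the method also gives (i) $k$ disjointly supported functions with Rayleigh quotients $O(\log^2 r)\lambda_k$, and (ii) an $O(\log r)$-approximation algorithm for $k$-way expansion that returns exactly $k$ sets.
\end{abstract}

\section{Introduction}

Finding many disjoint sparse cuts is a basic problem in graph partitioning. We are given a weighted graph and an integer $k$, and we look for $k$ disjoint sets of vertices, each having a small boundary relative to its weight. The best achievable ratio is the $k$-way expansion $\rho_k$. For $k=2$, Cheeger's inequality gives $\lambda_2/2\le\rho_2\le\sqrt{2\lambda_2}$. Miclo \cite{Miclo} conjectured an analogue for every $k$. Lee, Oveis Gharan and Trevisan \cite{LOT} proved it in the form $\rho_k=O(k^2)\sqrt{\lambda_k}$. They also proved $\rho_k=O(\sqrt{\lambda_{2k}\log k})$, and Louis et al.\ \cite{LRTV} independently obtained this with a larger multiple of $k$ in the index. Recently Li \cite{Li} proved $\rho_k=O(\sqrt{\lambda_k\log(k+1)})$. Noisy hypercubes show that this is tight in general graphs \cite{LOT}.

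Better bounds are expected in restricted families. For trees and cycles, no dependence on $k$ is needed \cite{Miclo,DJM}. Ge \cite{Ge} extended the result for trees to other graphs by shifting the index by the cyclomatic number. For planar graphs, Lee et al.\ \cite{LOT} proved $\rho_k=O(\sqrt{\lambda_{2k}})$, and for $K_r$-minor-free graphs they proved $\rho_k=O(r^2)\sqrt{\lambda_{2k}}$. Their constants blow up as the index $2k$ is lowered towards $k$. The change of index matters most when a graph has $k$ well-defined clusters, since $\lambda_{k+1}$ can then be arbitrarily larger than $\lambda_k$. This leaves the following question: do planar graphs satisfy $\rho_k=O(\sqrt{\lambda_k})$ with an absolute constant?

A similar loss appears in approximation algorithms. Daneshgar and Javadi \cite{DJ} showed that $\rho_k$ can be computed in polynomial time on trees. For the variant in which the sets must partition the graph, Louis and Makarychev \cite{LM} gave an $O_\varepsilon(\sqrt{\log n\log k})$-approximation that returns only $(1-\varepsilon)k$ sets. We know of no earlier constant-factor approximation for $\rho_k$ in planar graphs.

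In this work we answer the question positively for every proper minor-closed family, and we give such an approximation. Our starting point is the algorithm of Ahmadi, Galhotra, Khuller, Saha and Schwartz \cite{AGKSS} for min-max multicut and min-max correlation clustering, which builds on Bansal et al.\ \cite{BFK}. That algorithm does not round a whole solution at once. It extracts a batch of separate clusters from a relaxation, discounts what has been covered, solves the relaxation again, and removes overlaps by uncrossing. We use this scheme to make up a missing \emph{number of sets} rather than to cover missing vertices.

\section{Results \& High Level Ideas}

Throughout, $G=(V,E)$ is an undirected graph on $n$ vertices with positive edge weights $w$ and positive vertex weights $\mu$, and $1\le k\le n$. We write $w(S,T)$ for the weight of the edges between disjoint sets $S$ and $T$. We put $\delta(S)=w(S,V\setminus S)$ and $\phi(S)=\delta(S)/\mu(S)$.

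\begin{definition}[$k$-way Expansion]
$\rho_k$ is the minimum of $\max_i\phi(S_i)$ over all families of $k$ disjoint nonempty sets $S_1,\dots,S_k\subseteq V$.
\end{definition}

For functions on $V$, let $\langle f,g\rangle=\sum_v\mu(v)f(v)g(v)$ and $\norm{f}^2=\langle f,f\rangle$. The Laplacian and the energy are
\[
Lf(u)=\frac1{\mu(u)}\sum_{v:\,uv\in E}w_{uv}\big(f(u)-f(v)\big),\qquad
\En(f)=\sum_{uv\in E}w_{uv}\big(f(u)-f(v)\big)^2 ,
\]
so $\En(f)=\langle f,Lf\rangle$. The Rayleigh quotient is $R(f)=\En(f)/\norm f^2$. The eigenvalues of $L$ are $\lambda_1\le\dots\le\lambda_n$. When $\mu$ is the weighted degree, they are the eigenvalues of the normalized Laplacian. Our main theorem is the following.

\begin{theorem}\label{thm:cheeger}
Let $G$ be $K_r$-minor-free and let $\mu$ be the weighted degree. Then for every $k$,
\[
\lambda_k/2\;\le\;\rho_k\;\le\;O(\log r)\sqrt{\lambda_k}.
\]
In particular, $\rho_k=O(\sqrt{\lambda_k})$ in planar graphs.
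\end{theorem}

The factor is $O(\log(g+2))$ for graphs of genus $g$, and $O(\log (t+2))$ for graphs of treewidth $t$. By the noisy hypercube example, some dependence on $r$ is necessary. We do not determine the optimal dependence. We deduce Theorem \ref{thm:cheeger} from a statement about functions.

\begin{definition}[Dirichlet Eigenvalues]
For nonempty $S\subseteq V$, let $\lambda_1(S)\le\dots\le\lambda_{|S|}(S)$ be the eigenvalues of the form $\En$ restricted to the functions that vanish outside $S$. Put $\lambda_2(S)=\infty$ if $|S|=1$. Let $\Lambda_k$ be the minimum of $\max_i\lambda_1(S_i)$ over all families of $k$ disjoint nonempty sets.
\end{definition}

\begin{theorem}\label{thm:functions}
Let $G$ be $K_r$-minor-free, with arbitrary vertex weights. Then for every $k$ we have $\lambda_k/2\le\Lambda_k\le O(\log^2r)\lambda_k$.
\end{theorem}

The main step is a reduction that holds in every graph.

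\begin{theorem}\label{thm:reduction}
Let $D\ge1$. Suppose that for all $U\subseteq V$ and $1\le d\le|U|$, the set $U$ contains at least $3d/4$ disjoint nonempty sets $Q$ with $\lambda_1(Q)\le D\lambda_d(U)$. Then $\Lambda_k\le3\cdot10^5\,D\,\lambda_k$ for every $k$.
\end{theorem}

Finally, replacing eigenvectors by a linear program removes the square root.

\begin{theorem}\label{thm:approx}
There is a randomized algorithm that, given a $K_r$-minor-free graph with rational edge and vertex weights and an integer $k$, finds in expected polynomial time exactly $k$ disjoint nonempty sets of expansion at most $O(\log r)\cdot\rho_k$.
\end{theorem}

\subsection{High Level Ideas}

Random partitions produce three quarters of the sets we want. Following \cite{AGKSS,BFK}, we would like to keep these sets, solve the relaxation again on what remains, and repeat. There are two obstacles. First, one set found early may swallow many of the sets that we still need. Second, there are up to $\log_2k+1$ rounds, so even a constant loss per round would give a bound that depends on $k$.

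To overcome the first obstacle, we keep a set only if it is \emph{rigid}, which roughly means that it cannot be split into two good sets. A set that is not rigid counts twice. If $d$ sets are missing and a batch has $3d/4$ members, then either splitting finishes the job at once, or more than $d/2$ members are rigid. Thus a set is split at most once, at the very end.

To overcome the second obstacle, we never modify a set that we have kept, and every round starts again from the original bottom eigenspace. We show that a rigid set costs only one dimension of this space: after one linear constraint, low-energy functions are small on its core. It remains to cut these functions off to zero on all kept sets at once. Each set comes with a bounded function satisfying a pointwise inequality, and we call this a \emph{well}. Wells from different rounds may overlap heavily. However, their maximum satisfies the same inequality, so it provides a single cutoff whose cost is an absolute constant.

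Several ingredients come from elsewhere. The rounding in Section \ref{sec:round} is that of Lee et al.\ \cite{LOT}. Dyadic truncation is Maz'ya's method \cite{Mazya}, and identity (\ref{eq:gs}) is the classical ground-state transform. Splitting a set unless it expands internally is a familiar device; see \cite{OT}. The closest work is Li's \cite{Li}, which also combines geometric partitioning with adaptive projections and minimum-cut improvement at a single threshold. The normalization in our linear program is taken from \cite{LM}, and its metric constraints from \cite{AGKSS,BFK}.

\section{Higher-Order Cheeger Inequality in Minor-Closed Graph Families}

We first show that minor-free graphs satisfy the hypothesis of Theorem \ref{thm:reduction}. This is a version of \cite[Theorem 3.7]{LOT} inside an arbitrary set $U$.

\begin{theorem}\label{thm:batch}
Let $G$ be $K_r$-minor-free, $U\subseteq V$ and $1\le d\le|U|$. Then $U$ contains at least $3d/4$ disjoint nonempty sets $Q$ with $\lambda_1(Q)\le O(\log^2r)\lambda_d(U)$.
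\end{theorem}

We use the padded decompositions of Conroy and Filtser. For fixed $r$, those of Klein, Plotkin and Rao \cite{KPR} would suffice.

\begin{theorem}[\cite{CF}]\label{thm:padded}
There is $\beta=O(\log r)$, $\beta\ge1$, with the following property. Given a $K_r$-minor-free graph with nonnegative edge lengths and $\Delta>0$, one can sample in expected polynomial time a partition of the vertices into parts of diameter at most $\Delta$ such that
\[
\Pr[B(v,t)\not\subseteq P(v)]\le\beta t/\Delta\qquad\text{for all $v$ and all $t\ge0$.}
\]
Here $P(v)$ is the part containing $v$. Diameters and closed balls $B(v,t)$ refer to the shortest-path distance in the whole graph.
\end{theorem}

The bound is stated in \cite{CF} for $t/\Delta$ up to an absolute constant. For larger $t$ it is trivial once $\beta$ is increased. Edges of length zero can be contracted.

\subsection{Rounding the Spectral Embedding}\label{sec:round}

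We now prove Theorem \ref{thm:batch}. Write $\lambda=\lambda_d(U)$. Let $f_1,\dots,f_d$ be orthonormal eigenfunctions for $\lambda_1(U),\dots,\lambda_d(U)$. Put $F(v)=(f_1(v),\dots,f_d(v))$ and let $s(v)=|F(v)|$ be its Euclidean length. Then
\[
\sum_v\mu(v)s(v)^2=d,\qquad \sum_{uv\in E}w_{uv}|F(u)-F(v)|^2\le\lambda d,
\]
and $\sum_v\mu(v)(y\cdot F(v))^2=1$ for every unit vector $y$.

Let $W=\{v:s(v)>0\}\subseteq U$, and let $\bar v=F(v)/s(v)$ for $v\in W$. Give each edge $uv$ of $G[W]$ the length $\ell=|\bar u-\bar v|$, and sample a partition of $G[W]$ with $\Delta=1/4$. Put $t=1/(80\beta)$. For $v\in W$ and each part $P$, define
\[
\theta(v)=\min\{1,\ \dist(v,W\setminus P(v))/t\},\qquad \psi_P=s\,\theta\,\one_P .
\]

\paragraph{Each piece has small mass.} Fix $u\in P$. Every $v\in P$ has $|\bar u-\bar v|\le1/4$, so $\bar u\cdot\bar v\ge31/32$. Taking $y=\bar u$ gives $\norm{\psi_P}^2\le(32/31)^2<1.07$.

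\paragraph{The total mass is large.} Each $v\in W$ has $\theta(v)=1$ with probability at least $19/20$. Hence we may fix a partition with $\sum_P\norm{\psi_P}^2\ge0.95d$.

\paragraph{The total energy is small.} Let $X(v)=\theta(v)e_{P(v)}$, where the vectors $e_P$ are orthonormal. Consider an edge $uv$ of $G[W]$ of length $\ell$, with $s(u)\ge s(v)$. If its ends lie in the same part, then $|\theta(u)-\theta(v)|\le\ell/t$. Otherwise $\theta(u),\theta(v)\le\ell/t$. In both cases $|X(u)-X(v)|\le\sqrt2\,\ell/t$. Since $|X(u)|\le1$, the Cauchy--Schwarz inequality gives
\begin{align*}
|s(u)X(u)-s(v)X(v)|^2&\le\big(s(u)-s(v)+\sqrt2\,s(v)\ell/t\big)^2\\
&\le(1+2t^{-2})\big((s(u)-s(v))^2+s(u)s(v)\ell^2\big)\\
&=(1+2t^{-2})\,|F(u)-F(v)|^2 .
\end{align*}
An edge with $u\in W$ and $v\notin W$ contributes at most $s(u)^2=|F(u)-F(v)|^2$. Therefore $\sum_P\En(\psi_P)\le3t^{-2}\lambda d$.

\medskip
The pieces with $\En(\psi_P)>30t^{-2}\lambda\norm{\psi_P}^2$ thus have total mass at most $d/10$. The others have total mass at least $0.85d$, so at least $0.85d/1.07>3d/4$ of them are nonzero. Their supports are disjoint subsets of $U$ with first eigenvalue at most $30t^{-2}\lambda=O(\beta^2)\lambda$. This completes the proof of Theorem \ref{thm:batch}.

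\subsection{Wells}

In Sections 3.2 and 3.3 the graph is arbitrary and $\sigma>0$ is fixed. Expanding the contribution of each edge shows that, for all functions $f$ and $g$,
\begin{equation}\label{eq:gs}
\En(fg)=\sum_{uv\in E}w_{uv}\,g(u)g(v)\big(f(u)-f(v)\big)^2+\langle f^2g,Lg\rangle .
\end{equation}

\begin{definition}[Well]
A well is a function $h:V\to[0,1]$ together with a nonempty set $A\subseteq V$, its \emph{core}, such that $h\ge1/2$ on $A$ and
\begin{equation}\label{eq:well}
Lh+\sigma h\le32\sigma\one_A\qquad\text{at every vertex.}
\end{equation}
Its \emph{zone} is $Z=\{v:h(v)>1/4\}$. The well and its zone are \emph{rigid} if $\lambda_2(Z)\ge512\sigma$.
\end{definition}

\begin{lemma}\label{lem:exist}
If $\lambda_1(Q)\le\sigma$, then there is a well $(h,A)$ with $h=0$ outside $Q$.
\end{lemma}
\begin{proof}
For $A\subseteq Q$ and $h:V\to[0,1]$ vanishing outside $Q$, let
\[
J(h,A)=\En(h)+\sigma\norm h^2-64\sigma\sum_{v\in A}\mu(v)\big(h(v)-\tfrac12\big).
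\]
We first show that $J$ takes a negative value. Take a nonzero $f\ge0$ that vanishes outside $Q$ and has $R(f)\le\sigma$. For $j\in\mathbb Z$, put
\[
h_j=\min\{1,(2^{-j}f-1)_+\},\qquad A_j=\{v:f(v)\ge2^{j+1}\}.
\]
The functions $2^jh_j$ are nonnegative, nondecreasing functions of $f$, and their sum is $f$. Hence $\sum_j4^j\En(h_j)\le\En(f)$ and $\sum_j4^j\norm{h_j}^2\le\norm f^2$. If $2^{j+1}\le f(v)<2^{j+2}$, then $v\in A_j$ and $4^j>f(v)^2/16$. Hence $\sum_j4^j\mu(A_j)>\norm f^2/16$. Since $h_j=1$ on $A_j$,
\[
\sum_j4^jJ(h_j,A_j)<2\sigma\norm f^2-32\sigma\norm f^2/16=0 .
\]

Now let $(h,A)$ minimize $J$. The minimum is negative, so $A\ne\emptyset$. We have $h\ge1/2$ on $A$, because deleting from $A$ a vertex with $h(v)<1/2$ would decrease $J$. If $h(v)>0$, we may decrease $h(v)$, so
\[
0\ge\frac{\partial J}{\partial h(v)}=2\mu(v)\big(Lh+\sigma h-32\sigma\one_A\big)(v).
\]
If $h(v)=0$, then $Lh(v)\le0$. In both cases (\ref{eq:well}) holds at $v$. \qed
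\end{proof}

Let $\En_Z(f)$ denote the part of $\En(f)$ that comes from edges with both ends in $Z$.

\begin{lemma}\label{lem:zone}
Let $(h,A)$ be a well with zone $Z$, and let $g=(h-1/4)_+$.
\begin{enumerate}
\item[(a)] $\lambda_1(Z)\le128\sigma$.
\item[(b)] If the well is not rigid, then $Z$ contains two disjoint nonempty sets, each with first eigenvalue at most $512\sigma$.
\item[(c)] If the well is rigid and $\langle f,g^2\rangle=0$, then $16\sigma\norm{f\one_A}^2\le\En_Z(f)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The support of $g$ is $Z\supseteq A$, and $g\ge1/4$ on $A$. We have $g\ge h-1/4$ everywhere, with equality on $Z$. So on $Z$,
\begin{equation}\label{eq:sub}
Lg\le Lh\le32\sigma\one_A\le128\sigma g .
\end{equation}
Hence $\En(g)=\langle g,Lg\rangle\le128\sigma\norm g^2$.

(b) Let $p\ge0$ and $q$ be orthogonal eigenfunctions for $\lambda_1(Z)$ and $\lambda_2(Z)$. If $q$ does not change sign, then $p$ and $q$ have disjoint supports, and we take these supports. Otherwise its positive and negative parts $q_+$ and $q_-$ are nonzero. They satisfy $\En(q_\pm)\le\langle\pm Lq,q_\pm\rangle=\lambda_2(Z)\norm{q_\pm}^2$, and we take their supports.

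(c) We may assume $fg\ne0$, since otherwise $f$ vanishes on $A$. The functions $fg$ and $g$ are orthogonal and vanish outside $Z$. Therefore $R(fg)+R(g)\ge\lambda_1(Z)+\lambda_2(Z)\ge512\sigma$, and so $R(fg)\ge384\sigma$. On the other hand, (\ref{eq:gs}), (\ref{eq:sub}) and $0\le g\le1$ give
\[
\En(fg)\le\En_Z(f)+128\sigma\norm{fg}^2 .
\]
Hence $\En_Z(f)\ge256\sigma\norm{fg}^2\ge16\sigma\norm{f\one_A}^2$. \qed
\end{proof}

\subsection{Uncrossing}

The next lemma shows that deleting $N$ rigid zones shifts the index by only $N$. Only the zones have to be disjoint; the supports of the wells may overlap.

\begin{lemma}\label{lem:deflate}
Suppose $\sigma\ge192\lambda_k$. Let $(h_i,A_i)$, $1\le i\le N$, be $N<k$ rigid wells with disjoint zones $Z_i$. Put $U=V\setminus\bigcup_iZ_i$ and $d=k-N$. Then $|U|\ge d$ and $\lambda_d(U)\le576\lambda_k$.
\end{lemma}
\begin{proof}
The case $N=0$ is trivial. Let $g_i=(h_i-1/4)_+$. Let $M$ be the space of functions $f$ in the span of the first $k$ eigenfunctions of $L$ such that $\langle f,g_i^2\rangle=0$ for all $i$. Then $\dim M\ge d$. Fix $f\in M$, so that $\En(f)\le\lambda_k\norm f^2$. Put $A=\bigcup_iA_i$. Summing Lemma \ref{lem:zone}(c) over the disjoint zones gives
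\begin{equation}\label{eq:core}
16\sigma\norm{f\one_A}^2\le\En(f).
\end{equation}

Let $H=\max_ih_i$. If $H(v)=h_i(v)$, then $LH(v)\le Lh_i(v)$, because $H\ge h_i$ at the neighbors of $v$. Hence $LH+\sigma H\le32\sigma\one_A$ everywhere. Using (\ref{eq:gs}), $0\le H\le1$ and (\ref{eq:core}), we get
\begin{equation}\label{eq:H}
\En(fH)+\sigma\norm{fH}^2\le\En(f)+\langle f^2H,LH+\sigma H\rangle\le3\En(f).
\end{equation}

Our cutoff is $\chi=(1-4H)_+$, which vanishes outside $U$. Since $0\le1-\chi\le4H$, inequality (\ref{eq:H}) gives
\[
\norm{f-f\chi}^2\le16\norm{fH}^2\le\frac{48\lambda_k}{\sigma}\norm f^2\le\frac14\norm f^2 .
\]
Thus $\norm{f\chi}\ge\norm f/2$. In particular, the map $f\mapsto f\chi$ is injective on $M$.

It remains to bound $\En(f\chi)$. Fix an edge $uv$. For a function $p$, write $\nabla p=p(u)-p(v)$ and $\hat p=(p(u)+p(v))/2$. Then $\nabla(pq)=\hat p\,\nabla q+\hat q\,\nabla p$. Since $|\nabla\chi|\le4|\nabla H|$,
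\[
|\nabla(f\chi)|\le|\nabla f|+4|\hat f\,\nabla H|=|\nabla f|+4|\nabla(fH)-\hat H\,\nabla f|\le5|\nabla f|+4|\nabla(fH)| .
\]
By Minkowski's inequality and (\ref{eq:H}), $\En(f\chi)\le(5+4\sqrt3)^2\En(f)\le144\,\En(f)$. So $\{f\chi:f\in M\}$ is a space of dimension at least $d$, its functions vanish outside $U$, and their Rayleigh quotients are at most $576\lambda_k$. The lemma follows from the Courant--Fischer theorem. \qed
\end{proof}

\subsection{Covering \& Aggregation}

We state the covering procedure in general terms, since we use it again in Section \ref{sec:lp}. It works with nonempty sets called \emph{candidates}. Each candidate is either \emph{rigid} or comes with two disjoint nonempty subsets, its \emph{halves}.

\medskip
\begin{algorithm}[H]
$\mathcal Z\leftarrow\emptyset$\;
\While{true}{
$d\leftarrow k-|\mathcal Z|$\;
Find $m\ge3d/4$ disjoint candidates that are disjoint from all sets in $\mathcal Z$\label{line:batch}\;
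Let $b$ be the number of these candidates that are not rigid\;
\If{$m+b\ge d$}{
\Return $k$ sets chosen from $\mathcal Z$, the $m-b$ new rigid candidates, and the $2b$ halves of the others\;
}
Add the $m-b$ new rigid candidates to $\mathcal Z$\;
}
\caption{Covering Procedure}\label{alg:cover}
\end{algorithm}

\begin{lemma}\label{lem:cover}
Suppose line \ref{line:batch} succeeds whenever $\mathcal Z$ consists of fewer than $k$ disjoint rigid candidates. Then Algorithm \ref{alg:cover} stops within $\log_2k+1$ rounds and returns $k$ disjoint sets, each of which is a candidate or a half.
\end{lemma}
\begin{proof}
If $m+b\ge d$, then $|\mathcal Z|+m+b\ge k$ disjoint sets are available. Otherwise $b<d-m$, and the next value of $d$ is $d'=d-m+b$. It satisfies $0<d'<2(d-m)\le d/2$. \qed
\end{proof}

We can now prove the first three theorems.

\begin{proof}[of Theorem \ref{thm:reduction}]
If $\lambda_k=0$, then $G$ has at least $k$ components and $\Lambda_k=0$. Otherwise put $\sigma=576D\lambda_k$. The candidates are zones of wells, and their halves are given by Lemma \ref{lem:zone}(b).

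Consider line \ref{line:batch}, and let $U$ be the complement of the zones in $\mathcal Z$. Lemma \ref{lem:deflate} gives $\lambda_d(U)\le576\lambda_k$. By hypothesis, $U$ contains at least $3d/4$ disjoint sets $Q$ with $\lambda_1(Q)\le\sigma$. By Lemma \ref{lem:exist}, each of them contains the zone of a well. So line \ref{line:batch} succeeds. By Lemmas \ref{lem:cover} and \ref{lem:zone}, we obtain $k$ disjoint sets with first eigenvalue at most $512\sigma\le3\cdot10^5D\lambda_k$. \qed
\end{proof}

\begin{proof}[of Theorems \ref{thm:cheeger} and \ref{thm:functions}]
Theorems \ref{thm:reduction} and \ref{thm:batch} give $\Lambda_k=O(\log^2r)\lambda_k$. When $\mu$ is the weighted degree, the support of any nonzero $f$ contains a set of expansion at most $\sqrt{2R(f)}$ \cite[Section 2.2]{LOT}. Hence $\rho_k\le\sqrt{2\Lambda_k}=O(\log r)\sqrt{\lambda_k}$.

The lower bounds are standard. If $f_1,\dots,f_k$ have disjoint supports, then each edge meets at most two of the supports, so $\En(\sum_ia_if_i)\le2\sum_ia_i^2\En(f_i)$. This gives $\lambda_k\le2\Lambda_k$. Finally, $\Lambda_k\le\rho_k$ because $R(\one_S)=\phi(S)$. \qed
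\end{proof}

\section{Approximating $k$-Way Expansion in Minor-Closed Graph Families}\label{sec:lp}

In this section we prove Theorem \ref{thm:approx}. Fix a target value $\tau>0$. For $f\ge0$, let $\norm f_1=\sum_v\mu(v)f(v)$ and $\TV(f)=\sum_{uv\in E}w_{uv}|f(u)-f(v)|$. These are the integrals over $t>0$ of $\mu(\{f>t\})$ and $\delta(\{f>t\})$, respectively. So if $f\ne0$ and $\TV(f)\le\tau\norm f_1$, then some nonempty level set of $f$ has expansion at most $\tau$.

The role of wells is played by the following sets, which are the outputs of the cut improvement method of Lang and Rao \cite{LR}.

\begin{definition}[Tight Set]
A nonempty set $Z$ is tight if $\phi(Z)\le\tau$ and $\phi(X)\ge\phi(Z)$ for every nonempty $X\subseteq Z$.
\end{definition}

Every set $Q$ with $\phi(Q)\le\tau$ contains a tight set, namely a subset of minimum expansion. To find one, minimize $\TV(f)$ over the functions $f\ge0$ that vanish outside $Q$ and have $\norm f_1=1$. This is a linear program, and we take the best level set of its solution.

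\begin{lemma}\label{lem:tight}
Let $Z$ be tight.
\begin{enumerate}
\item[(a)] For every $X\subseteq Z$, we have $\delta(X)\le2w(X,Z\setminus X)+\tau\mu(X)$.
\item[(b)] For every $S\subseteq V$, we have $\delta(S\setminus Z)\le\delta(S)+\tau\mu(S\cap Z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $X\subseteq Z$, tightness gives
\begin{equation}\label{eq:tight}
\delta(Z\setminus X)\ge\phi(Z)\,\mu(Z\setminus X)\ge\delta(Z)-\tau\mu(X).
\end{equation}
The left side equals $\delta(Z)-w(X,V\setminus Z)+w(X,Z\setminus X)$. So $w(X,V\setminus Z)\le w(X,Z\setminus X)+\tau\mu(X)$, which implies (a). For (b), combine (\ref{eq:tight}) for $X=S\cap Z$ with the uncrossing inequality $\delta(S\setminus Z)+\delta(Z\setminus S)\le\delta(S)+\delta(Z)$. \qed
\end{proof}

\subsection{LP Relaxation}

The following program asks for $d$ sets that mostly avoid a given set $Y\subseteq V$. It has variables $x(v)\ge0$ and $z(u,v)=z(v,u)\ge0$, with $z(v,v)=0$. We write $\LP(G,d,Y)$ for its value, which is $\infty$ if it is infeasible.
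\begin{align}
\min\ &\textstyle\sum_{uv\in E}w_{uv}\,z(u,v)\notag\\
&z(u,v)\le z(u,v')+z(v',v)&&\forall u,v,v'\in V\label{c:tri}\\
&|x(u)-x(v)|\le z(u,v)\le x(u)+x(v)&&\forall u,v\in V\label{c:zero}\\
&\textstyle\sum_{v\in V}\mu(v)\big(x(u)+x(v)-z(u,v)\big)\le2&&\forall u\in V\label{c:spread}\\
&\textstyle\sum_{v\in V}\mu(v)x(v)=d,\qquad\sum_{v\in Y}\mu(v)x(v)\le d/40\label{c:mass}
\end{align}

\begin{lemma}\label{lem:relax}
Let $S_1,\dots,S_d$ be disjoint nonempty sets with $\mu(S_i\cap Y)\le\mu(S_i)/40$ for all $i$. Then $\LP(G,d,Y)\le\sum_i\phi(S_i)$.
\end{lemma}
\begin{proof}
Map each $v\in S_i$ to $e_i/\mu(S_i)\in\mathbb R^d$, and map all other vertices to $0$. Let $x$ be the $\ell_1$ norm and $z$ the $\ell_1$ distance. Constraints (\ref{c:tri}), (\ref{c:zero}) and (\ref{c:mass}) are immediate. The quantity $x(u)+x(v)-z(u,v)$ equals $2/\mu(S_i)$ if $u,v\in S_i$, and is zero if no set contains both vertices. This gives (\ref{c:spread}). The objective equals $\sum_i\phi(S_i)$. \qed
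\end{proof}

\subsection{Rounding Algorithm}

\begin{lemma}\label{lem:lpround}
Let $G$ be $K_r$-minor-free, and let $Y$ be a possibly empty union of disjoint tight sets. If $\LP(G,d,Y)\le\tau d/(1000\beta)$, then we can find in expected polynomial time at least $3d/4$ disjoint nonempty subsets of $V\setminus Y$ with expansion at most $\tau$.
\end{lemma}
\begin{proof}
Take an optimal solution and let $W=\{v:x(v)>0\}$. Give each edge $uv$ of $G[W]$ the length $\ell(uv)=z(u,v)/\min\{x(u),x(v)\}$. Sample a partition of $G[W]$ with $\Delta=1/20$, and put $\psi_P=x\one_P$ for each part $P$.

First we bound the mass of a piece. Let $u,v\in P$, and take a path from $v$ to $u$ of length at most $1/20$. By (\ref{c:zero}), crossing an edge of length $\ell$ multiplies $x$ by at most $1+\ell$. So $x\le e^{1/20}x(v)$ along the path. By (\ref{c:tri}), $z(u,v)\le\frac1{20}e^{1/20}x(v)\le0.053\,x(v)$. Therefore
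\[
x(u)+x(v)-z(u,v)\ge2\big(x(v)-z(u,v)\big)\ge2\cdot0.947\,x(v).
\]
All terms in (\ref{c:spread}) are nonnegative, so $\norm{\psi_P}_1\le1/0.947<1.06$.

Next we bound $\sum_P\TV(\psi_P)$. An edge $uv$ of $G[W]$ joins two different parts with probability at most $20\beta\ell(uv)$. In that case it contributes $w_{uv}$ times $x(u)+x(v)$, and $x(u)+x(v)\le2\min\{x(u),x(v)\}+z(u,v)$. Every other edge contributes at most $w_{uv}z(u,v)$. So the expected sum is at most $41\beta\cdot\LP(G,d,Y)$. By Markov's inequality, after at most two samples in expectation we have $\sum_P\TV(\psi_P)\le0.082\,\tau d$.

Now we uncross. Applying Lemma \ref{lem:tight}(b) to the tight sets one after another gives $\delta(S\setminus Y)\le\delta(S)+\tau\mu(S\cap Y)$ for all $S$. Let $\psi'_P=\psi_P\one_{V\setminus Y}$. Integrating over level sets gives $\TV(\psi'_P)\le\TV(\psi_P)+\tau\norm{\psi_P\one_Y}_1$. By (\ref{c:mass}),
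\[
\sum_P\TV(\psi'_P)\le0.107\,\tau d,\qquad\sum_P\norm{\psi'_P}_1\ge0.975\,d .
\]
So the pieces with $\TV(\psi'_P)\le\tau\norm{\psi'_P}_1$ have total mass at least $0.868d$. At least $0.868d/1.06>3d/4$ of them are nonzero. We return the best level set of each. \qed
\end{proof}

\subsection{Covering \& Aggregation}

We run Algorithm \ref{alg:cover} with tight sets as candidates. In this section, a tight set $Z$ is \emph{rigid} if $\LP(G[Z],2,\emptyset)>2\tau/(1000\beta)$. This can be tested in polynomial time.

\begin{lemma}\label{lem:split}
Let $G$ be $K_r$-minor-free and let $Z$ be tight.
\begin{enumerate}
\item[(a)] If $Z$ is not rigid, we can find in expected polynomial time two disjoint nonempty subsets of $Z$ with expansion at most $3\tau$ in $G$.
\item[(b)] If $Z$ is rigid, then $w(X,Z\setminus X)\ge\tau\mu(X)/(1000\beta)$ for every $X\subseteq Z$ with $\mu(X)\le\mu(Z)/2$.
\end{enumerate}
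\end{lemma}
\begin{proof}
(a) Apply Lemma \ref{lem:lpround} to the graph $G[Z]$ with $d=2$ and $Y=\emptyset$. It returns at least $3/2$ sets, hence at least two. Each of them satisfies $w(X,Z\setminus X)\le\tau\mu(X)$. Lemma \ref{lem:tight}(a) then gives $\phi(X)\le3\tau$.

(b) We may assume $X\ne\emptyset$. Lemma \ref{lem:relax}, applied in $G[Z]$ to the sets $X$ and $Z\setminus X$, gives $\LP(G[Z],2,\emptyset)\le2w(X,Z\setminus X)/\mu(X)$. \qed
\end{proof}

The next lemma is the counterpart of Lemma \ref{lem:deflate}.

\begin{lemma}\label{lem:lpdeflate}
Suppose $\tau\ge40000\beta\rho_k$. Let $Y$ be the union of $N<k$ disjoint rigid tight sets $Z_1,\dots,Z_N$, and let $d=k-N$. Then $\LP(G,d,Y)\le\tau d/(1000\beta)$.
\end{lemma}
\begin{proof}
Take $k$ disjoint sets of expansion at most $\rho_k$. For each $i$, at most one of them contains more than half of the weight of $Z_i$. Hence $d$ of them contain at most half of the weight of every $Z_i$. For each such set $S$, Lemma \ref{lem:split}(b) gives
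\[
\mu(S\cap Y)\le\frac{1000\beta}{\tau}\sum_iw(S\cap Z_i,Z_i\setminus S)\le\frac{1000\beta}{\tau}\,\delta(S)\le\frac{\mu(S)}{40}.
\]
By Lemma \ref{lem:relax}, $\LP(G,d,Y)\le d\rho_k\le\tau d/(1000\beta)$. \qed
\end{proof}

\begin{proof}[of Theorem \ref{thm:approx}]
If $G$ has at least $k$ components, we return $k$ of them. Otherwise
\[
\min_ew_e/\mu(V)\;\le\;\rho_k\;\le\;w(E)/\min_v\mu(v).
\]
We try as $\tau$ every power of two between $40000\beta$ times the lower bound and $80000\beta$ times the upper bound. There are polynomially many.

For each $\tau$ we run Algorithm \ref{alg:cover}. In line \ref{line:batch}, let $Y$ be the union of the sets in $\mathcal Z$. If $\LP(G,d,Y)>\tau d/(1000\beta)$, we abandon this $\tau$. Otherwise we apply Lemma \ref{lem:lpround} and replace each set it returns by a tight subset. The halves are supplied by Lemma \ref{lem:split}(a).

By Lemma \ref{lem:cover}, a run that is not abandoned returns $k$ disjoint nonempty sets of expansion at most $3\tau$. By Lemma \ref{lem:lpdeflate}, no run with $\tau\ge40000\beta\rho_k$ is abandoned. So the smallest successful $\tau$ is at most $80000\beta\rho_k$, and its sets have expansion $O(\log r)\cdot\rho_k$. Each run has $O(\log (k+1))$ rounds, and each round takes expected polynomial time. \qed
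\end{proof}

\end{document}
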